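\documentclass[12pt]{article}
\usepackage{amssymb}
\usepackage{amsmath}

\def\Z{\mathbb Z}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\cA{\mathcal A}
\def\cC{\mathcal C}
\def\cH{\mathcal H}
\def\cJ{\mathcal J}
\def\cM{\mathcal M}
\def\cT{\mathcal T}
\def\diag{\mathrm{diag}}
\def\qed{\hfill$\Box$\vspace{1ex}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title{The distortion of the Jacobian locus}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\cJ_g$ be the locus of Jacobians in the moduli space $\cA_g$ of principally polarized abelian varieties of dimension $g$. Ji and Leuzinger proved that $\cJ_g$ is coarsely dense in $\cA_g$. Farb asked how distorted it is, and the distortion has been expected to be exponential or infinite. We show that it is only additive: the intrinsic and the ambient distance of two Jacobians differ by at most $C\sqrt g\,\log g$, where $C$ is a universal constant. The preimage of $\cJ_g$ in the Siegel upper half space is undistorted as well. In contrast, for $g\geq 3$ the hyperelliptic locus admits no distortion function at all. We also treat arbitrary algebraic subvarieties of $\cA_g$. Each of them determines a union of faces of the asymptotic cone of $\cA_g$, and its distortion is either linear or infinite.
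\end{abstract}

\section{Introduction}

The {\it Siegel upper half space} $\cH_g$ consists of the complex symmetric $g\times g$ matrices $Z=X+iY$ with $Y$ positive definite. We normalize its invariant metric so that a tangent vector $B$ at $Z$ has length
$$\|B\|_Y:=\|Y^{-1/2}BY^{-1/2}\|_{HS},$$
where $\|\cdot\|_{HS}$ is the Hilbert-Schmidt norm. We write $d$ for the distance on $\cH_g$, and also on the {\it Siegel modular variety} $\cA_g=Sp(g,\Z)\backslash\cH_g$. Throughout, $g\geq2$.

A compact Riemann surface $M$ of genus $g$, together with a symplectic basis of $H_1(M,\Z)$, has a period matrix $\Pi(M)\in\cH_g$. This defines the Jacobian map $J:\cM_g\to\cA_g$ on the moduli space of Riemann surfaces. The Schottky problem asks for a description of the {\it Jacobian locus} $\cJ_g=J(\cM_g)$.

The metric study of $\cJ_g$ began with Buser and Sarnak \cite{BuS}, who showed that for large $g$ it lies in a part of $\cA_g$ of very small volume. Farb \cite[Problems 4.11, 4.12]{Fa} then posed two problems on its large scale geometry. The first concerns the asymptotic cone $\mathrm{Cone}_\infty(\cA_g)$, which by \cite{Hat}, \cite{JM}, \cite{L} is the Weyl chamber
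$$\cC:=\{s\in\R^g\mid s_1\geq\dots\geq s_g\geq0\}.$$
It asks which part of this cone is determined by $\cJ_g$. Ji and Leuzinger \cite{JL} proved that it is the whole cone, and that the same holds for the locus of hyperelliptic Jacobians.

The second problem concerns paths inside $\cJ_g$. For a path connected subset $V$ of $\cA_g$ or $\cH_g$, let $d_V(x,y)$ be the infimum of the lengths of paths in $V$ from $x$ to $y$. A {\it distortion function} for $V$ is a nondecreasing function $f:\R_{\geq0}\to\R_{\geq0}$ with $d_V\leq f(d)$ on $V\times V$.

\vspace{1ex}
\noindent{\bf Distortion problem:} {\em Determine the growth of the distortion functions of $\cJ_g$ in $\cA_g$.}
\vspace{1ex}

The expectation in \cite{Fa} is that the distortion is large, perhaps exponential. In \cite[\S 8]{JL} it is suggested that $\cJ_g$ is folded near infinity, to the extent that $d_{\cJ_g}$ may tend to infinity along pairs whose ambient distance tends to zero. Ji returned to the comparison of the two metrics in \cite{Ji}. We know that paper only from its abstract, which describes the problem as settled in a certain sense. We are not aware of any previous upper bound for $d_{\cJ_g}$ in terms of $d$.

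Our main result solves the distortion problem, with an estimate that is uniform in the genus. Neither of the two expectations is borne out.

\begin{theorem}\label{main}
There is a universal constant $C$ such that for all $g\geq2$ and all $x,y\in\cJ_g$,
$$d(x,y)\ \leq\ d_{\cJ_g}(x,y)\ \leq\ d(x,y)+C\sqrt g\,\log g .$$
In particular, the asymptotic cone of $(\cJ_g,d_{\cJ_g})$ is isometric to $\mathrm{Cone}_\infty(\cA_g)$.
\end{theorem}

Coarse density alone does not imply such a statement. In fact, the folding proposed in \cite{JL} does occur for the hyperelliptic locus $\mathcal{HJ}_g\subset\cJ_g$.

\begin{theorem}\label{hyp}
For $g\geq3$ there are $x_n,y_n\in\mathcal{HJ}_g$ with $d(x_n,y_n)\to0$ and $d_{\mathcal{HJ}_g}(x_n,y_n)\to\infty$. Hence $\mathcal{HJ}_g$ has no distortion function.
\end{theorem}

The problem can also be posed for the set $\widetilde\cJ_g\subset\cH_g$ of all period matrices. This version involves the group $Sp(g,\Z)$, and one might expect it to reflect the at least exponential distortion of the Torelli group \cite{BFP}. It does not.

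\begin{theorem}\label{cover}
For every $g\geq 2$ there is a constant $L_g$ such that $d_{\widetilde\cJ_g}\leq L_g\,d+L_g$. The inclusion $(\widetilde\cJ_g,d_{\widetilde\cJ_g})\to\cH_g$ is a quasi-isometry.
\end{theorem}

Finally we consider both of Farb's problems for an arbitrary subvariety. The two kinds of behaviour in Theorems \ref{main} and \ref{hyp} are essentially the only possible ones. In particular, exponential growth of the distortion never occurs.

\begin{theorem}\label{general}
Let $V\subset\cA_g$ be an irreducible, locally closed algebraic subvariety.

\textup{(1)} The subset $F_V$ of $\mathrm{Cone}_\infty(\cA_g)=\cC$ determined by $V$ is a union of closed faces of $\cC$, each of dimension at most $\dim_\C V$.

\textup{(2)} If $V$ has a distortion function, then $d_V\leq L\,d+C_V$, where $L$ depends only on $g$. If moreover $F_V$ is a single face, one can take $L=1$.
\end{theorem}

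The idea behind Theorem \ref{main} is the following. Suppose that a surface contains $g$ long tubes with planar complement. Then a holomorphic $1$-form has very little energy outside these tubes, so the complement can be rebuilt at almost no cost in the Siegel metric. We show that suitable tubes can be created on any surface by a deformation whose dilatation is polynomial in $g$. Only the lengths of the tubes then matter, and their logarithms are coordinates on $\cC$.

Several ingredients come from earlier work. Pants decompositions are obtained from Morse functions as in Hatcher and Thurston \cite{HT}. The use of graph models and Whitehead moves for estimates that are uniform in $g$ follows Rafi and Tao \cite{RT}, who showed that the thick part of $\cM_g$ has Teichm\"uller diameter of order $\log g$. The proof of Theorem \ref{cover} uses the fact that large unipotent elements become short in a cusp, which is familiar from \cite{LMR}.

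\section{The coarse geometry of Siegel modular varieties}

We need a projection $\cA_g\to\cC$ whose Lipschitz constant is exactly $1$. It is provided by the reduction theory of Stuhler \cite{Stu} and Grayson \cite{Gra}.

Let $Q$ be a positive definite quadratic form on $\Z^n$. Let $\delta_k(Q)$ be the minimum of $\log\det(Q|_L)$ over the subgroups $L$ of rank $k$, with $\delta_0=0$. The {\it canonical polygon} of $Q$ is the largest convex function on $[0,n]$ which is at most $\delta_k(Q)$ at each integer $k$. Let $\sigma(Q)\in\R^n$ be the nondecreasing sequence of its slopes on the $n$ unit intervals. We use the following standard facts (see \cite[\S1]{Gra}).
\begin{itemize}
\item Each vertex of the polygon is attained by a unique subgroup. These subgroups form a flag, the {\it canonical flag}.
\item The slopes of the dual form are the negatives of those of $Q$.
\item Let $L$ be a primitive subgroup such that no slope of $Q|_L$ exceeds a slope of the quotient form on $\Z^n/L$. Then the slopes of $Q$ are those of these two forms taken together.
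\end{itemize}
In particular, the slopes of a diagonal form are the logarithms of its entries.

\begin{lemma}\label{slope}
The map $\sigma$ is $1$-Lipschitz with respect to the metric $\mathrm{tr}\,(Q^{-1}dQ)^2$ on forms and the Euclidean metric on $\R^n$.
\end{lemma}

\emph{Proof}. For a flag $F$ of subgroups, let $\sigma_F(Q)$ be the slope vector of the polygon through the points $(\mathrm{rk}\,L,\log\det Q|_L)$, $L\in F$. Choose a $Q$-orthonormal basis adapted to $F$. In this basis the derivative of $\sigma_F$ is the orthogonal projection of $\dot Q$ to the block scalar matrices. So $\sigma_F$ is $1$-Lipschitz. The map $\sigma$ is continuous and equals $\sigma_F$ for the canonical flag $F$. Locally only finitely many flags are canonical. A continuous map which agrees at each point with one of finitely many $1$-Lipschitz maps is $1$-Lipschitz along geodesics. \qed

A point $Z=X+iY\in\cH_g$ defines the form
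$$Q_Z(m,n)={}^t(m+Xn)Y^{-1}(m+Xn)+{}^tnYn$$
on $\Z^g\oplus\Z^g$. The map $Z\mapsto Q_Z$ is equivariant and multiplies lengths by $\sqrt2$. The symplectic form identifies $Q_Z$ with its dual. Therefore
$$\sigma(Q_Z)=(-s_1,\dots,-s_g,s_g,\dots,s_1)$$
for a vector $s(Z)\in\cC$, which depends only on the class of $Z$ in $\cA_g$. In the other direction, for $t\in\cC$ we put
$$\iota(t):=i\,\diag(e^{t_1},\dots,e^{t_g}).$$

\begin{proposition}\label{height}
\textup{(1)} The map $s:\cA_g\to\cC$ is $1$-Lipschitz.

\textup{(2)} Let $D=\diag(h_1,\dots,h_g)$ with $h_1\geq\dots\geq h_g\geq1$. If $D\leq Y\leq cD$, then $|s(Z)-\log h|\leq\sqrt g\,\log c$. In particular $s(\iota(t))=t$.

\textup{(3)} The distance in $\cA_g$ from $x$ to $\iota(s(x))$ is bounded by a constant depending only on $g$.
\end{proposition}

\emph{Proof}. Part (1) follows from Lemma \ref{slope}. In (2), the subgroup $\{n=0\}$ carries the form $Y^{-1}$ and its quotient carries the form $Y$. Since $Y\geq I$, the slopes of $Y$ are nonnegative and those of $Y^{-1}$ are nonpositive. So $s(Z)$ is $\sigma(Y)$ in reverse order, and we apply Lemma \ref{slope} to $Y$ and $D$. By reduction theory $\iota(\cC)$ is a net in $\cA_g$ (see \cite[Proposition 2.2]{JL}). Together with (1) and (2) this gives (3). \qed

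Thus $s$ and $\iota$ induce the identification of $\mathrm{Cone}_\infty(\cA_g)$ with $\cC$.

\section{Degenerations of surfaces and period matrices}

In this section and the next, $c,C,K_0$ denote positive constants that do not depend on $g$. Their values may change from line to line.

\subsection{Quasiconformal deformations}

Let $\cT_g$ be the {\it Torelli space} of surfaces with a symplectic homology basis. The {\it Siegel length} of a piecewise smooth path in $\cT_g$ is the length of its image under $\Pi$. Let $\tilde\rho(M,M')$ be the infimum of the Siegel lengths of paths from $M$ to $M'$. For unmarked surfaces, let $\rho(M,M')$ be the infimum of $\tilde\rho$ over all markings. Then
$$d\leq d_{\cJ_g}\leq\rho\qquad\text{and}\qquad d\leq d_{\widetilde\cJ_g}\leq\tilde\rho .$$

The {\it energy} of a holomorphic $1$-form $\omega=\phi\,dz$ is $\|\omega\|^2=\int|\phi|^2\,dx\,dy$. If $\alpha\in\C^g$ is its vector of $a$-periods and $Y=\mathrm{Im}\,\Pi$, then $\|\omega\|^2={}^t\alpha Y\bar\alpha$. By Rauch's formula \cite{Ra}, an infinitesimal Beltrami differential $\mu$ changes the period matrix by
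\begin{equation}\label{rauch}
{}^t\alpha\,\dot\Pi\,\alpha=-2i\int\mu\,\phi^2\,dx\,dy .
\end{equation}
The operator norm of a complex symmetric matrix is the maximum modulus of its quadratic form on unit vectors. Hence every symmetric $B$ satisfies
\begin{equation}\label{op}
\|B\|_Y\leq\sqrt g\ \sup_{\alpha\neq0}\frac{|{}^t\alpha B\alpha|}{{}^t\alpha Y\bar\alpha}.
\end{equation}

\begin{lemma}\label{qc}
Let $M\to M'$ be a $K$-quasiconformal map whose Beltrami coefficient $\mu$ is supported in $W\subset M$. Let $M_t$, $0\leq t\leq1$, be the surface with Beltrami coefficient $t\mu$. Suppose that on each $M_t$ every holomorphic $1$-form has at most the fraction $\eta$ of its energy in $W$. Then
$$\rho(M,M')\leq\eta\sqrt g\,\log K.$$
In particular, one always has $\rho(M,M')\leq\sqrt g\,\log K$.
\end{lemma}

\emph{Proof}. Let $k=\|\mu\|_\infty$. The velocity of the path at time $t$ is a Beltrami differential on $M_t$ of norm at most $k/(1-t^2k^2)$, supported in $W$. The integral of this bound over $[0,1]$ is at most $\frac12\log K$. Now use (\ref{rauch}) and (\ref{op}). \qed

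\subsection{Model surfaces}

Let $P$ be the pair of pants obtained by gluing three flat cylinders $(\R/\Z)\times[0,1]$, each along one end, to a theta graph with edges of length $\frac12$. Its boundary circles have length $1$. Every permutation of them is induced by an orientation preserving isometry of $P$.

Let $\Gamma$ be a connected trivalent graph with $2g-2$ vertices, and give each edge $e$ a {\it height} $h_e\geq1$. Take a copy of $P$ for each vertex and a flat tube $U_e=(\R/\Z)\times[0,h_e]$ for each edge. Glue them along $\Gamma$ by isometries of the boundary circles, with arbitrary twists. We call the resulting Riemann surface a {\it model surface}.

Fix a spanning tree $T\subset\Gamma$. The remaining $g$ edges are called {\it handles}, and their heights are denoted by $h_1,\dots,h_g$. The cores of their tubes have planar complement, and we take them as the $a$-cycles of a symplectic basis. The period of $\omega$ along the core of any tube $U_e$ is then
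$$\alpha_e={}^tv_e\alpha,\qquad v_e\in\{0,\pm1\}^g .$$
For the $j$-th handle, $v_e$ is the $j$-th unit vector. For $e\in T$, the $j$-th entry of $v_e$ is nonzero exactly when $e$ lies on the path in $T$ joining the ends of the $j$-th handle. Note that $\sum_e|\alpha_e|^2\leq3g^2|\alpha|^2$.

On $U_e$ we expand $\phi=\sum_nc_ne^{2\pi inz}$, where $c_0=\alpha_e$. The energy of $\omega$ in $U_e$ is $h_e|\alpha_e|^2+E_e$, where $E_e\geq0$ is the energy of the nonconstant modes.

\begin{lemma}\label{energy}
On a model surface every holomorphic $1$-form satisfies
$$\sum_eh_e|\alpha_e|^2+\sum_eE_e\ \leq\ \|\omega\|^2\ \leq\ \sum_eh_e|\alpha_e|^2+Cg^2|\alpha|^2 .$$
In particular $Y\geq\diag(h_1,\dots,h_g)$, and $E_e\leq Cg^2|\alpha|^2$ for every $e$.
\end{lemma}

\emph{Proof}. The first inequality is clear. For the second we may assume that $\alpha$ is real, because ${}^t\alpha Y\bar\alpha$ is the sum of its values on $\mathrm{Re}\,\alpha$ and $\mathrm{Im}\,\alpha$. Let $\beta$ be any closed real $1$-form with $a$-periods $\alpha$. Both $\beta-\mathrm{Re}\,\omega$ and $*\mathrm{Re}\,\omega=\mathrm{Im}\,\omega$ are closed with vanishing $a$-periods. By the bilinear relations, $\beta-\mathrm{Re}\,\omega$ is therefore orthogonal to $\mathrm{Re}\,\omega$, and so
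\begin{equation}\label{dirichlet}
\|\omega\|^2\leq\int\beta\wedge*\beta .
\end{equation}
We take $\beta=\alpha_e\,dx$ on $U_e$. At each vertex the three boundary periods add up to zero. So $\beta$ extends over that copy of $P$ as a closed form, by a fixed rule which is linear in these periods. The total energy on the copies of $P$ is at most $C\sum_e|\alpha_e|^2$. \qed

\begin{lemma}\label{vary}
Consider a path of model surfaces along which only the heights vary, each of them monotonically. Suppose that all handles have height at least $g^5$ throughout. Then the Siegel length of the path is at most
$$\int\Big\|\sum_e\dot h_e\,v_e{}^tv_e\Big\|_Y\,dt+C .$$
\end{lemma}

\emph{Proof}. The Beltrami differential of the variation is $-\dot h_e/2h_e$ on $U_e$. So (\ref{rauch}) gives
$${}^t\alpha\,\dot\Pi\,\alpha=i\sum_e\dot h_e(\alpha_e^2+r_e),\qquad r_e=2\sum_{n>0}c_nc_{-n}.$$
We apply the inequality of arithmetic and geometric means to the energies of the modes $n$ and $-n$. Since $h_e\geq1$, this gives
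$$E_e\geq\sum_{n>0}2|c_nc_{-n}|\,\frac{\sinh2\pi nh_e}{2\pi n}\geq \exp(h_e)\,|r_e| .$$
By Lemma \ref{energy} we have $E_e\leq Cg^2|\alpha|^2\leq Cg^{-3}\|\omega\|^2$. By (\ref{op}), the term $r_e$ therefore contributes at most $Cg^{-5/2}\exp(-h_e)|\dot h_e|$ to the speed. The integral of this is at most $Cg^{-5/2}$ by monotonicity, and there are $3g-3$ edges. \qed

\subsection{Period matrices near a normal crossing divisor}

For Theorems \ref{hyp} and \ref{general} we need the nilpotent orbit theorem in weight one (see \cite{Sch}, \cite{FC}, and \cite{Fay} for curves).

\begin{proposition}\label{nilp}
Consider a family of principally polarized abelian varieties with unipotent monodromy over the complement of $t_1\cdots t_r=0$ in a polydisc with coordinates $(t,w)$. Put $t_j=e^{2\pi i\zeta_j}$. In a suitable symplectic basis, the period matrix near the origin is
$$Z=\sum_{j=1}^r\zeta_jN_j+\Psi(t,w).$$
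Here the $N_j$ are positive semidefinite integral matrices, $\Psi$ is holomorphic at the origin, and $\mathrm{Im}\,\Psi(0)$ is positive definite on $\bigcap_j\ker N_j$.

For the Jacobians of a smoothing of a stable curve, a node with smoothing parameter $t_j$ contributes $v\,{}^tv$ to $N_j$, where $v$ is its vanishing cycle. The restriction of $\Psi(0)$ to $\bigcap_j\ker N_j$ is a period matrix of the normalization.
\end{proposition}

\section{The distortion of the Jacobian locus}

The modulus of an annulus is its height divided by its circumference. The next lemma replaces Bers' theorem, which would only give moduli that are exponentially small in $g$.

\begin{lemma}\label{pants}
Every compact Riemann surface $M$ of genus $g$ has a pants decomposition whose curves are the cores of disjoint annuli of modulus at least $cg^{-3}$.
\end{lemma}

\emph{Proof}. Give $M$ its hyperbolic metric. Remove the collars of all closed geodesics shorter than a fixed small constant, each truncated at boundary length $1$. The remaining surface $\Sigma$ has area at most $4\pi(g-1)$, and its geometry is uniformly bounded up to the boundary. A net of fixed small mesh therefore yields a triangulation which makes $\Sigma$ uniformly bi-Lipschitz to a surface glued from at most $Cg$ unit equilateral triangles (compare \cite[\S4.5]{Bu}).

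Number the interior edges $1,\dots,N$, so that $N\leq Cg$. Let $u$ be the function on $\Sigma$ which is affine on the barycentric subdivision and has the following values: $0$ on $\partial\Sigma$ and at the vertices, $j$ at the midpoint of the $j$-th interior edge, and $N+1$ at the centres of the triangles.

For $1\leq j\leq N$, the only critical point at level $j$ is the midpoint of the $j$-th edge, and it is a simple saddle. Hence the level curves $u=j+\frac12$, $0\leq j\leq N$, cut $M$ into discs, annuli and pairs of pants. We discard the inessential curves and keep one curve from each remaining isotopy class. The result is a pants decomposition.

Each of its curves is the core of a component $A$ of some $u^{-1}((j,j+1))$, and these annuli are disjoint. Since $u$ increases by $1$ across $A$,
$$\mathrm{mod}(A)^{-1}\leq\int_A|\nabla u|^2\leq CN^2\,\mathrm{Area}(\Sigma)\leq Cg^3 .$$
\qed

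\begin{lemma}\label{model}
Every compact Riemann surface of genus $g$ admits a $Cg^3$-quasiconformal map to a model surface.
\end{lemma}

\emph{Proof}. Fix a small universal $\epsilon>0$. Stretch the annuli of Lemma \ref{pants} by a factor $Cg^3$, so that all their moduli exceed $\pi/\epsilon$. By the Schwarz lemma, the pants curves of the new surface have hyperbolic length at most $\epsilon$.

Around each of them take the part of the collar bounded by the two equidistant curves of length $1$. It is conformally a flat tube, with arclength preserved on the boundary. Its modulus is at least $1$ if $\epsilon$ is small. The complementary pairs of pants belong to a compact family, parametrized by the cuff lengths in $[0,\epsilon]^3$. So each of them has a $K_0$-quasiconformal map to $P$ which is isometric on the boundary. These maps and the tubes fit together to give a map to a model surface. \qed

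We now define the surfaces to which all others will be joined. Cutting the handles of $\Gamma$ at their midpoints gives a trivalent tree with $2g$ labelled leaves. For each $g$ we fix one such tree, and we fix twists for all the gluings. For $h_1\geq\dots\geq h_g\geq g^5$, let $S(h)$ be the corresponding model surface in which the handles have heights $h_j$ and all other edges have height $1$.

\begin{proposition}\label{standard}
For every $M\in\cM_g$ there is an $h$ with $\rho(M,S(h))\leq C\sqrt g\,\log g$.
\end{proposition}

\emph{Proof}. By Lemmas \ref{model} and \ref{qc} we may assume that $M$ is a model surface, with heights $h^0_e$. Choose the spanning tree $T$ with the least total height. If $e\in T$ lies on the path joining the ends of the $j$-th handle, then $h_e^0\leq h_j^0$, since otherwise we could exchange the two edges. Number the handles by decreasing height.

\vspace{1ex}
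{\it Step 1: lengthening the handles.} Replace $h_j^0$ by $h_j=g^5h_j^0$ for $j=1,\dots,g$. By Lemma \ref{qc} this costs at most $5\sqrt g\,\log g$.

\vspace{1ex}
{\it Step 2: shortening the tree.} Decrease the heights of all $e\in T$ to $1$. Since $Y\geq\diag(h_j)$, we have along the way
$$\|v_e{}^tv_e\|_Y={}^tv_eY^{-1}v_e\leq\sum_{j:\,(v_e)_j\neq0}\frac1{h_j}\leq\frac1{g^4h_e^0}.$$
By Lemma \ref{vary} the cost is at most $2g\cdot g^{-4}+C\leq C$.

\vspace{1ex}
{\it Step 3: changing the tree.} Any two trivalent trees with the same $2g$ labelled leaves are related by at most $Cg^2$ Whitehead moves on interior edges. Indeed, the leaves can be put in place one at a time, with $O(g)$ moves for each.

A move on $e\in T$ replaces the four-holed sphere $W=P\cup U_e\cup P$ by another one, $W'$, of the same kind, whose boundary circles are paired differently. As $h_e=1$, only a compact family of such surfaces occurs. So there is a $K_0$-quasiconformal map $W\to W'$ which respects the labels of the boundary circles and is isometric on them. We extend it by the identity.

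On the intermediate surfaces of Lemma \ref{qc}, the tubes of the handles are still conformally embedded. They carry energy at least $\sum_jh_j|\alpha_j|^2\geq g^5|\alpha|^2$. The energy in $W$ of the test form $\beta$ of Lemma \ref{energy} grows by a factor of at most $K_0$, and all edges of $T$ have height $1$. So (\ref{dirichlet}) gives
$$\|\omega\|^2\leq\sum_jh_j|\alpha_j|^2+Cg^2|\alpha|^2 .$$
Hence the fraction of the energy of $\omega$ in $W$ is at most $Cg^{-3}$. By Lemma \ref{qc} one move costs at most $Cg^{-5/2}$, and all moves together cost at most $C$.

\vspace{1ex}
{\it Step 4: correcting the twists.} The surface now differs from $S(h)$ only in its twists. These are corrected by shearing all tubes simultaneously. The shear has bounded dilatation, so it costs at most $C\sqrt g$. \qed

\subsection{The proof of Theorem \ref{main}}

Write $s(M)$ for $s(J(M))$. We prove the more precise estimate
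\begin{equation}\label{precise}
\rho(M,M')\leq|s(M)-s(M')|+C\sqrt g\,\log g .
\end{equation}
It implies the inequality in Theorem \ref{main}, by Proposition \ref{height}(1).

Choose $S(h)$ and $S(h')$ for $M$ and $M'$ as in Proposition \ref{standard}. Join them by the path of surfaces $S(h(t))$ along which $\log h(t)$ is affine in $t$. Put $D=\diag(h_j(t))$. Since $Y\geq D$, the matrix $Y^{-1/2}D^{1/2}$ is a contraction. Hence
$$\|\dot D\|_Y\leq\|D^{-1}\dot D\|_{HS}=\Big|\frac d{dt}\log h(t)\Big| ,$$
and Lemma \ref{vary} gives
$$\rho(S(h),S(h'))\leq|\log h-\log h'|+C .$$

On $S(h)$, Lemma \ref{energy} gives $D\leq Y\leq D+Cg^2I\leq CD$. By Proposition \ref{height}(2), $|s(S(h))-\log h|\leq C\sqrt g$. As $s$ is $1$-Lipschitz and $d\leq\rho$, it follows that
$$|s(M)-\log h|\leq C\sqrt g\,\log g .$$
The same holds for $M'$ and $h'$, and (\ref{precise}) follows.

The closure of $\cJ_g$ contains all products of elliptic curves \cite[\S4.1]{JL}, so $s(\cJ_g)$ is dense in $\cC$. Thus $s:(\cJ_g,d_{\cJ_g})\to\cC$ has dense image and changes distances by a bounded amount. This proves the assertion about the asymptotic cone. \qed

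\subsection{The proof of Theorem \ref{hyp}}

Let $M$ be hyperelliptic, with set of branch points $B$. Then $H_1(M,\Z/2)$ is canonically the group of even subsets of $B$ modulo complementation \cite[Ch.~IIIa]{Mu}. A simple closed curve in the sphere which encloses an even subset $S$ lifts to two curves, each of class $S$. We define the {\it type} of a homology class to be $\min(|S|,|B\setminus S|)$, where $S$ is its reduction modulo $2$.

On the open set $\mathcal U=\{s_1>s_2\}\subset\cA_g$, the canonical flag begins with a subgroup $\Z v$ of rank one. By uniqueness this subgroup is locally constant. The map $J:\cM_g\to\cJ_g$ is a homeomorphism: it is bijective, and it is proper because a singular curve of compact type has a decomposable Jacobian. Therefore the type of $v$ is a locally constant function on $\mathcal{HJ}_g\cap\mathcal U$.

Consider the two degenerations, as $t\to0$,
$$w^2=(z^2-t)\,p(z)\qquad\text{and}\qquad w^2=q(z)\prod_{k=1}^4(z-tb_k).$$
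Here $p$ and $q$ have degrees $2g$ and $2g-2$ and simple nonzero roots, and the $b_k$ are distinct. The first limit has one node. Its vanishing cycle has type $2$, and its normalization is an arbitrary hyperelliptic curve of genus $g-1$. The second stable limit consists of an elliptic curve $E$ and a curve $N$ of genus $g-2$, meeting in two nodes. The two vanishing cycles are homologous up to sign, and they have type $4$ because $g\geq3$.

In both cases we take the vanishing cycle as $a_1$, and we let $t>0$. Let $Z'$ be the period matrix of the normalization. By Proposition \ref{nilp},
$$\Pi=\begin{pmatrix} iy+O(1)&O(1)\\ O(1)&Z'+o(1)\end{pmatrix},$$
where $y$ is a constant multiple of $\log(1/t)$. Hence $d(\Pi,\diag(iy,Z'))\to0$ as $y\to\infty$. For large $y$ the canonical flag begins with $\Z a_1$, and $s_1-s_2\to\infty$.

Join $E$ and $N$ at Weierstrass points and smooth the node within the hyperelliptic locus. This shows that the matrix $Z'$ of the first family can be chosen arbitrarily close to that of the second. A diagonal argument now gives points $x_n$ of type $2$ and $y_n$ of type $4$ such that $d(x_n,y_n)\to0$ and $(s_1-s_2)(x_n)\to\infty$. Every path in $\mathcal{HJ}_g$ from $x_n$ to $y_n$ must leave $\mathcal U$. Since $s$ is $1$-Lipschitz, its length is at least $(s_1-s_2)(x_n)/\sqrt2$. \qed

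\section{The Jacobian locus in the Siegel upper half space}

In this section constants may depend on $g$. Let $\cT_g^c$ be the space of stable curves of compact type with a symplectic homology basis (see \cite{Ha}). It is a complex manifold on which $Sp(g,\Z)$ acts, and $\cT_g$ is the complement of a divisor in it. The period map extends holomorphically to $\cT_g^c$. For $g=2$ it is an isomorphism onto $\cH_2$.

We define $\tilde\rho$ on $\cT^c_g$ by Siegel lengths, as before. A path can be pushed off a divisor by a $C^1$-small perturbation. So the values of $\tilde\rho$ on $\cT_g$ do not change.

For a diagonal matrix $\tau\in\cH_g$ put $\Phi(\tau):=\Pi^{-1}(\tau)\subset\cT_g^c$. By a {\it block} we mean a subgroup $Sp(2,\Z)\subset Sp(g,\Z)$ which acts on two of the $g$ symplectic coordinate planes and fixes the others.

\begin{lemma}\label{fibre}
Let $\tau$ and $\tau'$ be diagonal.

\textup{(1)} The set $\Phi(\tau)$ has $\tilde\rho$-diameter zero.

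\textup{(2)} We have $\tilde\rho(\Phi(\tau),\Phi(\tau'))\leq d(\tau,\tau')$.

\textup{(3)} If $\gamma$ lies in a block, then $\tilde\rho(\Phi(\tau),\gamma\Phi(\tau))\leq d(\tau,\gamma\tau)$.
\end{lemma}

\emph{Proof}. (1) The decomposition of a principally polarized abelian variety into indecomposable factors is unique. So the components of positive genus of a curve in $\Phi(\tau)$ are the elliptic curves with periods $\tau_{11},\dots,\tau_{gg}$, each with its standard marking up to sign. On each of them we move all nodes to a single point. This does not change the period matrix. The elliptic curves are now tails, and the signs can be removed by their involutions. For $g\geq3$ the remaining data form a point of the connected variety $\overline{\cM}_{0,g}$, and for $g=2$ no data remain. Thus any two points of $\Phi(\tau)$ are joined by a path inside $\Phi(\tau)$. Such a path has Siegel length zero.

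(2) The geodesic from $\tau$ to $\tau'$ consists of diagonal matrices. It is the period path of a family of chains of elliptic curves.

(3) The geodesic from $\tau$ to $\gamma\tau$ moves only in one factor $\cH_2$. There it is the period path of a family of marked curves of genus $2$ and compact type. We attach a fixed chain of the other $g-2$ elliptic curves along a section which avoids the nodes. This gives a path from $\Phi(\tau)$ to $\Pi^{-1}(\gamma\tau)=\gamma\Phi(\tau)$ of the required length. \qed

\begin{lemma}\label{local}
For every $R$ there is a constant $C_R$ with the following property. If $t,t'\in\cC$ and $\gamma,\gamma'\in Sp(g,\Z)$ satisfy $d(\gamma\iota(t),\gamma'\iota(t'))\leq R$ in $\cH_g$, then
$$\tilde\rho\big(\gamma\Phi(\iota(t)),\gamma'\Phi(\iota(t'))\big)\leq C_R .$$
\end{lemma}

\emph{Proof}. Proposition \ref{height} gives $|t-t'|\leq R$. By Lemma \ref{fibre}(2) and invariance we may therefore assume that $t=t'$ and $\gamma'=1$, after doubling $R$. Write $\iota(t)=a\cdot iI$ with $a=\diag(e^{t/2},e^{-t/2})$. The hypothesis says that $a^{-1}\gamma a$ lies in a fixed compact set.

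Suppose that the lemma fails along a sequence $(a_n,\gamma_n)$. After passing to a subsequence, each simple root is either bounded on $a_n$ or tends to infinity. Let $L\ltimes N$ be the standard parabolic subgroup whose Levi factor $L$ has the bounded roots as its simple roots. The matrix entries of $\gamma_n$ outside this parabolic are integers that tend to $0$. So for large $n$ we have $\gamma_n=\ell_nu_n$ with $\ell_n\in L(\Z)$ and $u_n\in N(\Z)$, and both $a_n^{-1}\ell_na_n$ and $a_n^{-1}u_na_n$ are bounded.

Conjugation by $a_n^{\pm1}$ is bounded on $L$. So we may assume that $\ell_n=\ell$ is constant. The group $L(\Z)$ is a product of groups $GL(k,\Z)$ and at most one group $Sp(k,\Z)$. Hence $\ell$ is a product of elements of $L(\Z)$ each of which lies in a block.

For a fixed order of the roots, multiplication of the root subgroups of $N$ is an isomorphism onto $N$ over $\Z$, and it commutes with conjugation by $a_n$ \cite{St}. So $u_n$ is a product of at most $g^2$ integral root elements whose conjugates by $a_n^{-1}$ are bounded. Every root subgroup lies in a block.

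Thus $\gamma_n$ is a product of a bounded number of elements of blocks, each of which moves $a_n\cdot iI$ by a bounded distance. Lemma \ref{fibre}(1), (3) and the triangle inequality give a contradiction. \qed

\subsection{The proof of Theorem \ref{cover}}

We first show that every $M\in\cT_g$ is at bounded $\tilde\rho$-distance from some set $\gamma\Phi(\iota(t))$. Put $t=s(M)$, and choose $M'\in\cT_g$ with $\tilde\rho(M',\Phi(\iota(t)))\leq1$. Then $|s(M')-s(M)|\leq1$. By (\ref{precise}), $\tilde\rho(M,\gamma M')$ is bounded for a suitable $\gamma$, as claimed.

Now let $M_0,M_1\in\cT_g$. Divide the geodesic from $\Pi(M_0)$ to $\Pi(M_1)$ into at most $d(\Pi(M_0),\Pi(M_1))+1$ segments of length at most $1$. By Proposition \ref{height}(3), each division point is at bounded distance from a point $\gamma\iota(t)$. At the two ends we use the pairs $(\gamma,t)$ of the previous paragraph. Applying Lemma \ref{local} to consecutive points, we obtain
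$$\tilde\rho(M_0,M_1)\leq L_g\,d(\Pi(M_0),\Pi(M_1))+L_g .$$
Finally, $\widetilde\cJ_g$ is a net in $\cH_g$, because its closure contains all the points $\gamma\iota(t)$. \qed

\section{The coarse geometry of subvarieties of $\cA_g$}

Let $V$ be as in Theorem \ref{general}. In this section constants may depend on $V$. For positive semidefinite matrices, $A\asymp B$ means $C^{-1}B\leq A\leq CB$.

\begin{proposition}\label{sectors}
There are finitely many closed faces $F_\nu$ of $\cC$, of dimension at most $\dim_\C V$, and maps $\varphi_\nu:F_\nu\to V$ with the following properties.

\textup{(1)} Every point of $V$ is at bounded $d_V$-distance from some $\varphi_\nu(F_\nu)$.

\textup{(2)} We have $d(\varphi_\nu(s),\iota(s))\leq C$ for $s\in F_\nu$.

\textup{(3)} We have $d_V(\varphi_\nu(s),\varphi_\nu(s'))\leq|s-s'|+C$ for $s,s'\in F_\nu$.
\end{proposition}

\emph{Proof}. Let $V'$ be a resolution of a component of the preimage of $V$ in the moduli space with level $3$ structure. Then $V'\to V$ is surjective. Choose a smooth projective compactification of $V'$ with normal crossing boundary. The local monodromies are unipotent, so Proposition \ref{nilp} applies near each point of the compactification.

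Put $y_j=\mathrm{Im}\,\zeta_j$. Rescaling the $t_j$ adds a multiple of $i\sum_jN_j$ to $\Psi$. Using this and compactness, we cover $V'$ by finitely many regions $\{y_j\geq1,\ |w|\leq1\}$ on which $\Psi$ has bounded derivatives and
$$Y=\sum_jy_jN_j+\mathrm{Im}\,\Psi,\qquad\mathrm{Im}\,\Psi\asymp I .$$
We subdivide each region according to the order of the $y_j$. It suffices to construct one face and one map for the piece $y_1\geq\dots\geq y_r$.

\vspace{1ex}
{\it Construction and proof of (1).} Since $Y\geq C^{-1}I$, we can move $w$ and the real parts of the $\zeta_j$, taken in $[0,1]$, to $0$ along a path of bounded length. Call an index $j$ {\it essential} if the image of $N_j$ is not contained in the sum of the images of $N_1,\dots,N_{j-1}$. If $j$ is not essential, then
$$N_j\leq C\sum_{i<j,\ i\text{ essential}}N_i\leq\frac C{y_j^0}\,Y ,$$
where $y_j^0$ is the initial value of $y_j$. This remains true while the inessential coordinates are decreased to $1$ and the essential ones are kept fixed. The term $\zeta_jN_j$ therefore contributes a bounded length to this motion. So does $\Psi$, because each $t_j$ has bounded variation.

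We absorb the inessential terms, which are now constant, into $\Psi$, and renumber the essential indices as $1,\dots,m$. Put $y_{m+1}=1$. Let $R_j$ be the image of $N_1+\dots+N_j$, and let $k_j=\dim R_j$ and $k_0=0$. Let $F$ be the face of $\cC$ consisting of the vectors $s$ which are constant on each range $k_{j-1}<i\leq k_j$ and vanish for $i>k_m$. Its dimension is $m\leq\dim_\C V$. For $s\in F$, let $\varphi(s)$ be the point with $y_j=\exp(s_{k_j})$. Then (1) holds.

\vspace{1ex}
{\it Proof of (2).} The $R_j$ form a rational flag. After a change of basis in $GL(g,\Z)$ they are the standard coordinate subspaces. Then $N_1+\dots+N_j\asymp\diag(I_{k_j},0)$, and summation by parts gives $Y\asymp\diag(e^{s_1},\dots,e^{s_g})$. As $\mathrm{Re}\,Z$ is bounded, (2) follows.

\vspace{1ex}
{\it Proof of (3).} Put $M_j=\sum_{i\leq j}y_iN_i$ and $A_j=Y^{-1/2}M_jY^{-1/2}$. Let $P_j$ be the orthogonal projection onto $Y^{-1/2}R_j$, which is the image of $A_j$. Since $0\leq A_j\leq I$, we have $A_j\leq P_j$. We claim that
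\begin{equation}\label{proj}
0\leq P_j-A_j\leq C\,\frac{y_{j+1}}{y_j}\,P_j .
\end{equation}
Let $\xi\in Y^{-1/2}R_j$ and $u=Y^{-1/2}\xi$, and let $u'$ be the Euclidean projection of $u$ to $R_j$. As $Yu\in R_j$, the vector $u$ is $Y$-orthogonal to $R_j^\perp=\ker M_j$. Hence ${}^tuYu\leq{}^tu'Yu'$. Moreover $Y-M_j\leq Cy_{j+1}I$, and $M_j\geq C^{-1}y_jI$ on $R_j$. Therefore
$$|\xi|^2={}^tuYu\leq\Big(1+C\frac{y_{j+1}}{y_j}\Big)\,{}^tu'M_ju'=\Big(1+C\frac{y_{j+1}}{y_j}\Big)\,{}^t\xi A_j\xi ,$$
which proves (\ref{proj}).

Now follow the straight segment from $s$ to $s'$. The numbers $\lambda_j=\dot y_j/y_j$ are constant along it, and $\lambda_{m+1}=0$. We have
$$\dot Z=i\sum_{j=1}^m(\lambda_j-\lambda_{j+1})M_j+\dot\Psi .$$
The projections $P_j$ are nested, so
$$\Big\|\sum_j(\lambda_j-\lambda_{j+1})P_j\Big\|_{HS}^2=\sum_j(k_j-k_{j-1})\lambda_j^2=|\dot s|^2 .$$
By (\ref{proj}), replacing $A_j$ by $P_j$ changes the speed by at most $C\,|\frac d{dt}(y_{j+1}/y_j)|$. The ratio $y_{j+1}/y_j$ is monotone along the segment and lies in $(0,1]$, so this error has bounded integral. The term $\dot\Psi$ also contributes a bounded length, since each $y_j$ is monotone. This proves (3). \qed

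\subsection{The proof of Theorem \ref{general}}

By Proposition \ref{sectors}(1) and (2), $V$ is at finite Hausdorff distance from $\iota(\bigcup_\nu F_\nu)$. Hence $F_V=\bigcup_\nu F_\nu$, which is the first assertion.

Suppose that $V$ has a distortion function. By Proposition \ref{sectors}(2),
\begin{equation}\label{glue}
d_V(\varphi_\nu(s),\varphi_{\nu'}(s))\leq C\qquad\text{for }s\in F_\nu\cap F_{\nu'} .
\end{equation}
By Proposition \ref{sectors}(1) it suffices to estimate $d_V(x,y)$ for $x=\varphi_\nu(s)$ and $y=\varphi_{\nu'}(s')$. By Proposition \ref{height} we have $|s-s'|\leq d(x,y)+C$.

In the linear coordinates $s_1-s_2,\dots,s_{g-1}-s_g,s_g$ the chamber $\cC$ is an orthant. Let $s''$ be the coordinatewise minimum of $s$ and $s'$ in these coordinates. Then $s''\in F_\nu\cap F_{\nu'}$, and
$$|s-s''|+|s''-s'|\leq L|s-s'|$$
with $L$ depending only on $g$. Proposition \ref{sectors}(3) and (\ref{glue}) give $d_V(x,y)\leq L\,d(x,y)+C$.

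If $F_V$ is a single face, then it is one of the $F_\nu$. By (\ref{glue}) we may use this one index for both $x$ and $y$, and then we obtain $L=1$. \qed

\section{Remarks on the folding of $\cJ_g$ inside $\cA_g$}

The pairs of surfaces proposed in \cite[\S8]{JL} are smoothings of two chains made of the same four elliptic curves in different orders. With compatible markings, both chains lie in one set $\Phi(\tau)$. By Lemma \ref{fibre}(1), for fixed elliptic curves the intrinsic distance between the two smoothings tends to zero with the smoothing parameters. The shortcut runs close to the curves of compact type, where the points of attachment can slide without changing the Jacobian. For hyperelliptic curves the nodes cannot slide freely, and the type of the shortest period survives as an obstruction. This accounts for the difference between Theorems \ref{main} and \ref{hyp}.

Two questions are not answered here. First, we do not know the optimal order in $g$ of the additive constant in Theorem \ref{main}. In our proof the factor $\log g$ enters only through Lemma \ref{model} and Step 1 of Proposition \ref{standard}. Second, our results concern large scales. They exclude pairs with $d$ bounded and $d_{\cJ_g}\to\infty$, but they do not determine the best distortion function near $0$.

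\end{document}
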